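\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Extremal problems for clamped plates of fractional order and for plates under compression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ball minimises the first Dirichlet eigenvalue of $(-\Delta)^s$ under a volume constraint, for every real $s>1$ and in every dimension $d\geq2s+1$. The same holds for all subcritical Poincar\'e--Sobolev constants, which gives in particular a Saint--Venant inequality. No assumption is made on the sign of the eigenfunction or on the regularity of the domain. We also treat the operator $\Delta^2-\tau\Delta$ with $\tau<0$. For $d\geq8$ the ball is optimal for every compression up to its buckling load. As $d\to\infty$ it remains optimal up to twice that load, and the factor two is sharp.
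\end{abstract}

\maketitle

\section{Introduction}

We study the optimal shapes of two families of operators related to the clamped plate. The first consists of the powers $(-\Delta)^s$ with real $s>1$, which are nonlocal unless $s$ is an integer. Set
$$
E_s(u)=\int_{\R^d}|\xi|^{2s}|\hat u(\xi)|^2d\xi,
$$
and, for an open set $\Omega\subset\R^d$ of finite volume, let $H_0^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\R^d)$. The quantities of interest are
$$
\lambda_{s,q}(\Omega)=\min_{u\in H_0^s(\Omega)\setminus\{0\}}\frac{E_s(u)}{\|u\|_q^2},\qquad
T_s(\Omega)=\max_{u\in H_0^s(\Omega)\setminus\{0\}}\frac{\left(\int u\right)^2}{E_s(u)}.
$$
Thus $\lambda_{s,2}(\Omega)$ is the first Dirichlet eigenvalue of $(-\Delta)^s$, and $T_s(\Omega)$ is the torsional rigidity. Our first main result identifies the extremal shapes.

\begin{thmx}[Faber--Krahn and Saint--Venant inequalities of real order]\label{thmA}
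Let $s>1$ be real, $d\geq2s+1$ and $1\leq q<2d/(d-2s)$. Let $\Omega\subset\R^d$ be an open set of finite volume and $B$ a ball of the same volume. Then
$$
\lambda_{s,q}(\Omega)\geq\lambda_{s,q}(B)\qquad\text{and}\qquad T_s(\Omega)\leq T_s(B).
$$
Equality in either inequality forces $\Omega$ to be a ball up to a set of measure zero.
\end{thmx}

To our knowledge, no such inequality was known for any non-integer $s>1$ in any dimension $d\geq2$. The case $s=q=2$ is Rayleigh's conjecture for $d\geq5$.

The second family is $\Delta^2-\tau\Delta$ with $\tau<0$, which models a plate under lateral compression. Its first eigenvalue is
$$
\Gamma(\Omega,\tau)=\min_{u\in H_0^2(\Omega)\setminus\{0\}}\frac{\int(\Delta u)^2+\tau\int|\nabla u|^2}{\int u^2}.
$$
It vanishes when $-\tau$ reaches the buckling load $\Lambda(\Omega)$, and is negative beyond it. We write $\nu=d/2-1$ and denote by $j_{\nu,i}$ the positive zeros of the Bessel function $J_\nu$. For a ball of radius $R$ one has $\Lambda(B)=j_{\nu+1,1}^2/R^2$.

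\begin{thmx}[Plates under compression]\label{thmB}
Let $\Omega\subset\R^d$ be an open set of finite volume and $B$ a ball of the same volume, of radius $R$.
\begin{enumerate}
\item If $d\geq8$ and $-\Lambda(B)\leq\tau<0$, then $\Gamma(\Omega,\tau)\geq\Gamma(B,\tau)$, with equality only if $\Omega$ is a ball up to a set of measure zero.
\item For every $\delta>0$ there is $d_\delta$ such that, if $d\geq d_\delta$, the same conclusion holds for $-(2-\delta)\Lambda(B)\leq\tau<0$.
\item The factor $2$ is optimal. For $\tau=-(j_{\nu,1}^2+j_{\nu,2}^2)/R^2$, which equals $-(2+o(1))\Lambda(B)$ as $d\to\infty$, some ellipsoid of the same volume has a smaller first eigenvalue than $B$.
\end{enumerate}
\end{thmx}

\begin{remark}
We do not settle Theorem~\ref{thmA} for $d<2s+1$, nor Theorem~\ref{thmB}(1) for $d\leq7$. In particular, dimensions two and three are not covered. The condition $d\geq2s+1$ is the exact range of our argument (Remark~\ref{rmk:sharp}), but we have no reason to think that the inequality fails outside it.
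\end{remark}

\subsection*{Motivations and state-of-the-art}

For $0<s\leq1$, the Faber--Krahn inequality follows from the P\'olya--Szeg\H{o} principle \cite{AL}. For $s=2$ it was proved by Nadirashvili \cite{Nad} for $d=2$ and by Ashbaugh and Benguria \cite{AB} for $d=2,3$, building on Talenti's two-ball method \cite{Tal}. The cases $d=4,5$ were obtained recently by Suragan \cite{Sur} and by Dai, Sun and Zhang \cite{DSZ1}. The corresponding statement for the buckling load was announced by Tang and Zhang \cite{TZ} in the plane and extended to $d\leq47$ in \cite{DSZ2}. It is the endpoint $\tau=-\Lambda(B)$ of Theorem~\ref{thmB}(1).

Freitas and Leylekian \cite{FL} asked what happens between the Laplacian and the bilaplacian. For $\Delta^2-\tau\Delta$ with $\tau\geq0$, they proved a Saint--Venant inequality, and a Faber--Krahn inequality for domains whose first eigenfunction has one sign. The powers $(-\Delta)^s$ are the other natural interpolating family, and there the classical tools fail as soon as $s>1$. Abatangelo and Jarohs \cite{AJ} showed that the polarisation inequality is reversed for $1<s<3/2$, that the P\'olya--Szeg\H{o} inequality fails, and that first eigenfunctions may change sign. They nevertheless proved the Faber--Krahn inequality for $d=1$. The proofs for $s=2$ quoted above rely on the locality of the operator.

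For $\tau<0$, Ashbaugh, Benguria and Mahadevan treated small compressions in dimensions two and three (see the account in \cite{FL}). Beyond the buckling load the problem is closely related to that of the first real transmission eigenvalue. In the plane, Colbrook and Drysdale \cite{CD} show that the disk is optimal for large contrast and is beaten by ellipses at a resonance. Theorem~\ref{thmB}(3) is the $d$-dimensional version of the latter observation.

\subsection*{Sketch of the proofs}

\subsubsection*{Radial symmetry}
We minimise over all functions whose support has a given measure. We deform a minimiser $u$ by letting the same conformal flow act on every sphere centred at a well-chosen point, and we average over the $d$ coordinate flows. To second order, the averages of $\int|u|^q$ and of the volume do not change. The average of $E_s$ is computed with the Mellin transform. For $d\geq2s+1$ it strictly decreases unless $u$ is radial. No Euler--Lagrange equation and no regularity of the support are needed.

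Averaging a second variation over the conformal gradient fields of the sphere goes back to Lawson and Simons \cite{LS} and Xin \cite{Xin}. The choice of the centre is in the spirit of Weinberger \cite{Wei}. See \cite{WYY} for a recent use of conformal variations in a Sobolev inequality with a barycentre constraint.

\subsubsection*{Removing the holes}
A radial minimiser could still be supported on a union of annuli, and these interact when $s$ is not an integer. We write its profile as a one-sided fractional integral, keep a non-negative density carried by the support, and push this density towards the origin in a volume-preserving way. The idea of modifying a derivative of the profile is taken from \cite{Tal,Nad}. For compression we use a similar displacement, after factorising the operator as in \cite{FL}.

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} collects preliminary facts and Section~\ref{sec:second} contains the second variation. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:A} and~\ref{sec:B}. A differentiability lemma is postponed to the Appendix.

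\subsection*{Notations}
\begin{itemize}
\item[$\cdot$] $B_r$: the ball of radius $r$ centred at the origin. We write $x=r\omega$ with $\omega\in\Sp$.
\item[$\cdot$] $\V(u)=|\{u\neq0\}|$. Functions on $\R^d$ are real-valued.
\item[$\cdot$] $\dot H^s$: the completion of $C_c^\infty(\R^d)$ for $E_s$, when $0<s<d/2$.
\item[$\cdot$] $\Pi_\ell$: the projection of $L^2(\Sp)$ onto spherical harmonics of degree $\ell$.
\item[$\cdot$] $\Gamma(\cdot)$, with a single argument: Euler's function.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Throughout this section, $0<s<d/2$.

\subsection*{Mellin transform}
The space $C_c^\infty(\R^d\setminus\{0\})$ is dense in $\dot H^s$. To $u\in\dot H^s$ we associate its \emph{transform of order $s$},
$$
g(t,\omega)=\frac1{\sqrt{2\pi}}\int_0^\infty r^{d/2-s-it}u(r\omega)\frac{dr}{r}.
$$
It diagonalises the energy \cite{Her,Yaf}:
\begin{equation}\label{eq:mellin}
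E_s(u)=\sum_{\ell\geq0}\int_\R m_s(\ell+\nu,t)\|\Pi_\ell g(t)\|^2dt,\qquad
m_s(b,t)=4^s\left|\frac{\Gamma\left(\frac{b+1+s+it}2\right)}{\Gamma\left(\frac{b+1-s+it}2\right)}\right|^2.
\end{equation}
For instance, $m_1=b^2+t^2$ and $m_2=((b-1)^2+t^2)((b+1)^2+t^2)$.

\subsection*{Radial functions}
Let $L^2_c=L^2((0,\infty),y^{c-1}dy)$. Consider the Weyl integrals \cite{SKM}
$$
\I^aH(y)=\frac1{\Gamma(a)}\int_y^\infty(z-y)^{a-1}H(z)\,dz\quad(a>0),\qquad \I^0H=H.
$$
They preserve positivity, satisfy $\I^a\I^{a'}=\I^{a+a'}$, and map $L^2_c$ boundedly into $L^2_{c-2a}$ if $c>2a$. For $\operatorname{Re}\zeta>0$ one has $\I^ay^{-\zeta-a}=\frac{\Gamma(\zeta)}{\Gamma(\zeta+a)}y^{-\zeta}$. Take $\zeta=(d/2-s+it)/2$ and compare with the term $\ell=0$ in \eqref{eq:mellin}. It follows that the radial elements of $\dot H^s(\R^d)$ are exactly the functions $u(x)=(\I^sH)(|x|^2)$ with $H\in L^2_{d/2+s}$, and that
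\begin{equation}\label{eq:weyl}
E_s(u)=2^{2s-1}|\Sp|\int_0^\infty H(y)^2y^{d/2+s-1}dy.
\end{equation}

\subsection*{Choice of the origin}
Let $f\geq0$ be integrable and nonzero. The function $y\mapsto\int(|x-y|-|x|)f(x)dx$ is convex, differentiable and coercive. Placing the origin at its minimum point, we obtain
\begin{equation}\label{eq:centre}
\int_{\R^d}\omega_if\,dx=0,\qquad i=1,\dots,d.
\end{equation}

\subsection*{Concentration-compactness}
Fix $\chi\in C_c^\infty(B_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$, and set $\chi_L=\chi(\cdot/L)$.

\begin{lemma}\label{lem:cc}
Let $s>1$ and $1\leq q<2d/(d-2s)$. Let $(u_n)$ be bounded in $H^s(\R^d)$, with $\V(u_n)$ bounded and $\|u_n\|_q=1$. Up to translations and a subsequence, $u_n\rightharpoonup u\neq0$ and $\V(u)\leq\liminf\V(u_n)$. Moreover, $v_n=(1-\chi_L)u_n$ satisfies
\begin{align*}
E_s(v_n)&\leq E_s(u_n)-E_s(u)+o(1),&\V(v_n)&\leq\V(u_n)-\V(u)+o(1),\\
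E_1(v_n)&=E_1(u_n)-E_1(u)+o(1),&\|v_n\|_q^q&=1-\|u\|_q^q+o(1),
\end{align*}
where $o(1)$ refers to the limit $n\to\infty$ followed by $L\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $\sup_y\int_{y+B_1}u_n^2\to0$. By Lions' lemma \cite{Lio} and interpolation, $u_n\to0$ in $L^r$ for $2<r<2d/(d-2s)$. Since $\V(u_n)$ is bounded, H\"older's inequality gives $u_n\to0$ in $L^q$, which is false. We may therefore assume that $u_n\rightharpoonup u\neq0$, with convergence a.e., in $L^q_{loc}$ and in $H^1_{loc}$. This yields the two equalities, and Fatou's lemma yields the statements on $\V$.

For the energy, we use $||\xi|^s-|\eta|^s|\leq C|\xi-\eta|(|\xi-\eta|^{s-1}+|\eta|^{s-1})$. By Young's inequality,
$$
\|[(-\Delta)^{s/2},\chi_L]w\|_2\leq CL^{-1}\|w\|_{H^s}\qquad(L\geq1).
$$
Hence $E_s((1-\chi_L)u)=o(1)$ and $E_s((1-\chi_L)(u_n-u))\leq E_s(u_n-u)+o(1)$. Finally, $E_s(u_n-u)=E_s(u_n)-E_s(u)+o(1)$ by weak convergence.
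\end{proof}

\section{Behaviour of the energy under conformal flows of spheres}\label{sec:second}

Let $X_i$ be the spherical gradient of the coordinate $\omega_i$, and let $\phi^i_\eps$ be its flow on $\Sp$. We define
$$
(T^i_\eps u)(r\omega)=u(r\phi^i_\eps(\omega)).
$$
The brackets $\langle\cdot\rangle$ denote the average of a quantity over the $2d$ maps $T=T^i_{\pm\eps}$.

\subsection{The averaged second variation}

\begin{proposition}\label{prop:var}
\begin{enumerate}
\item For $f\in L^1(\R^d)$ there are numbers $c_i$ with $\sum_ic_i=0$ such that
$$
\int T^i_\eps f=\int f+\eps(d-1)\int\omega_if+\eps^2c_i+O(\eps^3).
$$
\item For $0<s<d/2$ and $u\in\dot H^s$, the functions $\eps\mapsto E_s(T^i_\eps u)$ are $C^2$, and
$$
\langle E_s(Tu)\rangle=E_s(u)-\frac{\eps^2}dQ_s(u)+o(\eps^2).
$$
Here, with $g$ the transform of order $s$ of $u$,
\begin{align*}
Q_s(u)&=\sum_{\ell\geq1}\ell(\ell+d-2)\int_\R D_s(\ell+\nu,t)\|\Pi_\ell g(t)\|^2dt,\\
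D_s(b,t)&=m_s(b,t)-\frac{b+\nu}{2b}m_s(b-1,t)-\frac{b-\nu}{2b}m_s(b+1,t).
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $X_i$ as a derivation. Its adjoint in $L^2(\Sp)$ is $X_i^*=-X_i+(d-1)\omega_i$, and $\sum_iX_i^2=\Delta_{\Sp}$. The Jacobian of $\phi^i_{-\eps}$ equals
$$
1+\eps X_i^*1+\tfrac{\eps^2}2(X_i^*)^21+O(\eps^3)
$$
uniformly on the sphere. Since $\sum_i(X_i^*)^21=\Delta_{\Sp}1=0$, this proves (1).

For (2), let $M=M(t)=\sum_\ell m_s(\ell+\nu,t)\Pi_\ell$. The map $T^i_\eps$ acts on $g(t,\cdot)$ by composition with $\phi^i_\eps$. By Lemma~\ref{lem:C2}, $E_s(T^i_\eps u)$ is $C^2$, and its second derivative at $0$ is the integral in $t$ of the quadratic form of
$$
MX_i^2+2X_i^*MX_i+(X_i^*)^2M
$$
evaluated at $g(t)$. The sum of these operators over $i$ is $2M\Delta_{\Sp}+2\sum_iX_i^*MX_i$. It commutes with rotations, so it is scalar on each space of spherical harmonics.

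Let $Y$ be a homogeneous harmonic polynomial of degree $\ell\geq1$, and set $b=\ell+\nu$. On the sphere, $\omega_iY=\omega_i^-Y+\omega_i^+Y$, where $\omega_i^-Y=\partial_iY/(2b)$ has degree $\ell-1$ and $\omega_i^+Y$ has degree $\ell+1$. Consequently,
\begin{equation}\label{eq:X}
X_iY=\partial_iY-\ell\omega_iY=(\ell+d-2)\,\omega_i^-Y-\ell\,\omega_i^+Y.
\end{equation}
We have $\sum_i\|\partial_iY\|^2=2b\ell\|Y\|^2$ and $\sum_i\|X_iY\|^2=\ell(\ell+d-2)\|Y\|^2$. The components of degree $\ell-1$ therefore carry the fraction $(b+\nu)/(2b)$ of the latter sum, and those of degree $\ell+1$ carry the fraction $(b-\nu)/(2b)$. Thus the scalar is $-2\ell(\ell+d-2)D_s(b,t)$. It is zero for $\ell=0$. Taylor's formula concludes the proof.
\end{proof}

\subsection{Sign of the second variation}

Direct computation gives
\begin{equation}\label{eq:D12}
D_1=d-3,\qquad D_2=2(d-5)b^2+2(d-3)t^2+1.
\end{equation}
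For general $s$ the sign comes from a functional equation.

\begin{proposition}\label{prop:sign}
Let $s>1$ and $d\geq2s+1$. Then $D_s(b,t)>0$ for all $b\geq d/2$ and $t\in\R$. Hence $Q_s(u)>0$ unless $u$ is radial.
\end{proposition}

\begin{proof}
We fix $t$ and omit it from the notation. Since $\Gamma(z+1)=z\Gamma(z)$, we may define
$$
n(b)=\frac{m_s(b-1)}{(b-s)^2+t^2}=\frac{m_s(b+1)}{(b+s)^2+t^2}>0.
$$
Set $P(b)=m_s(b)/n(b)$ and $h(b)=b^2+t^2-s(s-1)$. Note that $h(b)>0$ because $b\geq s+1/2$. Then
\begin{equation}\label{eq:D}
\frac{D_s(b)}{n(b)}=P(b)-(b^2+t^2+s^2-2s\nu)=P(b)-h(b)+s(d-2s-1).
\end{equation}
It suffices to prove that $\rho=P/h$ is greater than $1$.

With $N=b(b+1)+t^2-s(s-1)$, the two expressions for $n$ give
$$
P(b)P(b+1)=((b+s)^2+t^2)((b+1-s)^2+t^2)=N^2+(2s-1)^2t^2.
$$
On the other hand,
$$
h(b)h(b+1)=(N-b)(N+b+1)=N^2+t^2-s(s-1).
$$
Therefore
$$
\rho(b)\rho(b+1)=1+\frac{s(s-1)(1+4t^2)}{h(b)h(b+1)}.
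$$
The numbers $a_k=\log(\rho(b+k)\rho(b+k+1))$ are thus positive and strictly decreasing to $0$. By Stirling's formula, $\rho(b+k)\to1$ as $k\to\infty$. Hence $\log\rho(b)=\sum_{k\geq0}(-1)^ka_k>0$.
\end{proof}

\begin{remark}\label{rmk:sharp}
The same computation shows that $P(b)-h(b)\to0$ as $b\to\infty$. By \eqref{eq:D}, if $d<2s+1$ then $D_s(b,t)<0$ for large $b$.
\end{remark}

\section{Faber--Krahn inequality of real order}\label{sec:A}

Let $s,d,q$ be as in Theorem~\ref{thmA}, and set $p=2s/d+2/q-1>0$. By the Sobolev and H\"older inequalities, there is a smallest constant $C_*$ such that
\begin{equation}\label{eq:best}
\|u\|_q^2\leq C_*\V(u)^pE_s(u)\qquad\text{for all }u\in H^s(\R^d)\text{ with }\V(u)<\infty.
\end{equation}
This inequality is invariant under dilations. A nonzero function for which it is an equality is called an \emph{extremal}.

\subsection{Existence and symmetry of extremals}

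\begin{proposition}\label{prop:radial}
Extremals exist, and each of them is radial about some point.
\end{proposition}

\begin{proof}
Choose $u_n$ with $\|u_n\|_q=\V(u_n)=1$ and $C_*E_s(u_n)\to1$. This sequence is bounded in $H^s(\R^d)$. Let $u$ and $v_n$ be given by Lemma~\ref{lem:cc}. Set $e=C_*E_s(u)$ and $v=\V(u)$, which both lie in $(0,1]$. Applying \eqref{eq:best} to $u$ and to $v_n$, we find
$$
\|u\|_q^q\leq e^{q/2}v^{pq/2},\qquad1-\|u\|_q^q\leq(1-e)^{q/2}(1-v)^{pq/2}.
$$
The exponents add up to $\gamma=1+qs/d>1$. By H\"older's inequality, the right-hand sides are $\theta^\gamma$ and $\theta'^\gamma$ with $\theta>0$ and $\theta+\theta'\leq1$. Their sum is at least $1$, so $\theta=1$. Hence $e=v=\|u\|_q=1$, and $u$ is an extremal.

Now let $u$ be any extremal, and choose the origin so that \eqref{eq:centre} holds for $f=|u|^q$. We apply \eqref{eq:best} to the $2d$ functions $Tu$, take logarithms and average. By concavity of the logarithm,
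$$
\frac2q\left\langle\log\|Tu\|_q^q\right\rangle\leq\log C_*+p\log\langle\V(Tu)\rangle+\log\langle E_s(Tu)\rangle.
$$
We use Proposition~\ref{prop:var}(1) twice. For $f=|u|^q$ there is no first-order term, so the left-hand side is $\log\|u\|_q^2+O(\eps^3)$. For the indicator function of $\{u\neq0\}$, it gives $\langle\V(Tu)\rangle=\V(u)+O(\eps^3)$. Since $u$ is an extremal, we obtain $\langle E_s(Tu)\rangle\geq E_s(u)+O(\eps^3)$. Thus $Q_s(u)\leq0$, and $u$ is radial by Proposition~\ref{prop:sign}.
\end{proof}

\subsection{Resolution of the radial problem}

\begin{proposition}\label{prop:ball}
If $u$ is a radial extremal, then $u$ has one sign and $\{u\neq0\}$ is a ball up to a set of measure zero.
\end{proposition}

Write $h=d/2$ and $s=k+\sigma$, with $k\geq1$ an integer and $0\leq\sigma<1$. By \eqref{eq:weyl}, $u(x)=F(|x|^2)$ with $F=\I^sH$ and $H\in L^2_{h+s}$. Let $G=\I^\sigma H$, so that $F=\I^kG$. The function $F$ is continuous on $(0,\infty)$, and $S=\{F\neq0\}$ is open. The derivative of a locally absolutely continuous function vanishes a.e. on its zero set. Hence
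\begin{equation}\label{eq:supp}
\I^jG=0\quad\text{a.e. outside }S,\qquad j=0,\dots,k.
\end{equation}
When $\sigma>0$, the density $H$ need not vanish outside $S$. We first replace it by one that does.

\begin{lemma}\label{lem:K}
There is $K\geq0$, vanishing outside $S$, such that $|G|\leq\I^\sigma K$ and $\|K\|_{L^2_{h+s}}\leq\|H\|_{L^2_{h+s}}$.
\end{lemma}

\begin{proof}
If $\sigma=0$, take $K=|G|$. Let $\sigma>0$. By \eqref{eq:weyl} in dimension $d+2k$ and with order $\sigma$, the function $G(|x|^2)$ belongs to $\dot H^\sigma(\R^{d+2k})$, with norm a fixed multiple of $\|H\|_{L^2_{h+s}}$. As $\sigma<1$, taking the absolute value does not increase this norm. Thus $|G|=\I^\sigma H_1$ with $\|H_1\|_{L^2_{h+s}}\leq\|H\|_{L^2_{h+s}}$.

We claim that Marchaud's formula
$$
H_1(y)=\lim_{\delta\to0}\frac{\sigma}{\Gamma(1-\sigma)}\int_{(1+\delta)y}^\infty\frac{|G(y)|-|G(z)|}{(z-y)^{1+\sigma}}\,dz
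$$
holds in $L^2_{h+s}$. Indeed, the truncated operator has Mellin multiplier
$$
\frac{\sigma}{\Gamma(1-\sigma)}\int_{1+\delta}^\infty\frac{1-w^{-\zeta}}{(w-1)^{1+\sigma}}\,dw,\qquad\operatorname{Re}\zeta=\frac{h+k-\sigma}2.
$$
It is bounded by $C|\zeta|^\sigma$ uniformly in $\delta$, and it converges to $\Gamma(\zeta+\sigma)/\Gamma(\zeta)$, whose modulus is comparable to $|\zeta|^\sigma$. The claim follows by dominated convergence.

In particular, $H_1\leq0$ a.e. where $G=0$, and so a.e. outside $S$. We take for $K$ the positive part of $H_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ball}]
We close the gaps of $S$ by means of
$$
\eta(y)=\left(h\int_{S\cap(0,y)}z^{h-1}dz\right)^{1/h}\leq y,\qquad Y=\eta(\infty).
$$
Up to null sets, $\eta$ is an increasing bijection from $S$ onto $(0,Y)$. It preserves the measure $y^{h-1}dy$, which corresponds to the volume in $\R^d$. On $S$ we have $\eta'=(y/\eta)^{h-1}\geq1$.

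Let $y\in S$ and $z>y$. Then $\eta(z)\leq(z^h-y^h+\eta(y)^h)^{1/h}$. The right-hand side is concave in $z$, with slope $\eta'(y)$ at $z=y$. Hence
\begin{equation}\label{eq:slope}
\eta(z)-\eta(y)\leq\eta'(y)(z-y).
\end{equation}

Define $K^\sharp(\eta(y))=K(y)$ for $y\in S$, and $K^\sharp=0$ beyond $Y$. Set $G^\sharp=\I^\sigma K^\sharp$, $F^\sharp=\I^kG^\sharp$ and $u^\sharp(x)=F^\sharp(|x|^2)$. Then $\V(u^\sharp)\leq\V(u)$, and
\begin{equation}\label{eq:energy}
\|K^\sharp\|_{L^2_{h+s}}^2=\int_SK^2\eta^sy^{h-1}dy\leq\int_SK^2y^{s+h-1}dy\leq\|H\|_{L^2_{h+s}}^2.
\end{equation}
Thus $E_s(u^\sharp)\leq E_s(u)$.

Next, $G^\sharp(\eta(y))\,\eta'(y)\geq|G(y)|$ for a.e. $y\in S$. This is clear if $\sigma=0$. If $\sigma>0$, then \eqref{eq:slope} and $\eta'\geq1$ give
$$
G^\sharp(\eta(y))=\frac1{\Gamma(\sigma)}\int_{S\cap(y,\infty)}(\eta(z)-\eta(y))^{\sigma-1}K(z)\eta'(z)\,dz\geq\eta'(y)^{\sigma-1}\I^\sigma K(y)\geq\frac{|G(y)|}{\eta'(y)}.
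$$
Integrating and using \eqref{eq:supp}, we get
$$
(\I^1G^\sharp)(\eta(y))=\int_{S\cap(y,\infty)}G^\sharp(\eta(z))\eta'(z)\,dz\geq|\I^1G(y)|.
$$
Repeating this step $k-1$ more times, again with \eqref{eq:supp} and $\eta'\geq1$, we obtain $F^\sharp\circ\eta\geq|F|$ on $S$. Therefore $\|u^\sharp\|_q\geq\|u\|_q$.

Since $u$ is an extremal, all these comparisons of norms are equalities. By \eqref{eq:energy}, $\eta(y)=y$ a.e. on $\{K>0\}$. So $S$ has full measure in $(0,y_1)$, where $y_1$ is the essential supremum of $\{K>0\}$. As $|F|\leq\I^sK$ vanishes beyond $y_1$, the set $\{u\neq0\}$ is a ball up to a null set. Finally, equality of the $L^q$ norms gives $|F|=F^\sharp$, which is positive on $(0,y_1)$. By continuity, $F$ has one sign.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

By \eqref{eq:best}, $\lambda_{s,q}(\Omega)\geq C_*^{-1}|\Omega|^{-p}$. By Propositions~\ref{prop:radial} and~\ref{prop:ball}, there is a non-negative extremal $U$ with $\{U\neq0\}=B$ up to a null set. It belongs to $H_0^s(B)$, as one sees by dilating and mollifying. Hence $\lambda_{s,q}(B)=C_*^{-1}|B|^{-p}$, which proves the first inequality.

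If equality holds, a minimiser $u\in H_0^s(\Omega)$ is an extremal with $\V(u)=|\Omega|$. Up to null sets, $\Omega=\{u\neq0\}$ is then a ball.

Finally, take $q=1$. Since $U\geq0$,
$$
T_s(\Omega)\leq\lambda_{s,1}(\Omega)^{-1}\leq\lambda_{s,1}(B)^{-1}=T_s(B).
$$
This gives the second inequality and its case of equality.\qed

\section{Plates under compression}\label{sec:B}

By scaling we assume $|\Omega|=|B_1|$. We write $\kappa=-\tau$ and $j=j_{\nu,1}$, and define
$$
\mu=\mu(\kappa)=\inf\left\{\frac{E_2(u)-\kappa E_1(u)}{\|u\|_2^2}:\ u\in H^2(\R^d),\ 0<\V(u)\leq|B_1|\right\}\geq-\frac{\kappa^2}4.
$$
Then $\Gamma(\Omega,-\kappa)\geq\mu$. The form
$$
A(u)=E_2(u)-\kappa E_1(u)-\mu\|u\|_2^2
$$
is non-negative whenever $\V(u)\leq|B_1|$. A \emph{minimiser} is a nonzero $u$ with $\V(u)\leq|B_1|$ and $A(u)=0$.

\subsection{Existence and symmetry of minimisers}

\begin{proposition}\label{prop:radialB}
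Let $d\geq6$ and
$$
0<\kappa\leq\kappa_d:=2^{1+2/d}\,\frac{d-5}{d-3}\,j^2.
$$
Then minimisers exist, and each of them is radial about some point.
\end{proposition}

The proof uses the inequality of Freitas and Henrot \cite{FH}, according to which two equal balls minimise the first twisted Dirichlet eigenvalue:
\begin{equation}\label{eq:FH}
\int|\nabla v|^2\geq2^{2/d}j^2\int v^2\qquad\text{if }v\in H^1(\R^d),\quad\int v=0,\quad\V(v)\leq|B_1|.
\end{equation}
It is stated in \cite{FH} for bounded open sets. The form above follows by approximation, since $v\in H_0^1(O)$ for open sets $O$ of volume arbitrarily close to $\V(v)$.

\begin{proof}
An $L^2$-normalised minimising sequence $(u_n)$ is bounded in $H^2(\R^d)$. Lemma~\ref{lem:cc} gives $0\leq A(v_n)\leq A(u_n)-A(u)+o(1)$. Thus $A(u)\leq0$, and the weak limit $u$ is a minimiser.

Let $u$ be any minimiser, and choose the origin so that \eqref{eq:centre} holds for the indicator function of $\{u\neq0\}$. By Proposition~\ref{prop:var}(1),
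$$
\V(T^i_{\pm\eps}u)=\V(u)(1+\eps^2c_i+O(\eps^3))\qquad\text{with }\sum_ic_i=0.
$$
We dilate each $T^i_{\pm\eps}u$ to restore the volume $\V(u)$. For $k=0,1,2$, this changes $E_k$ by $\eps^2c_i(2k/d-1)E_k(u)+o(\eps^2)$, and these changes average to $o(\eps^2)$. The form $A$ is non-negative on the dilated functions, and $\langle\|Tu\|_2^2\rangle=\|u\|_2^2+O(\eps^3)$. Hence
\begin{equation}\label{eq:stab}
Q_2(u)-\kappa Q_1(u)\leq0.
\end{equation}

For $i<k$, let $L_{ik}=x_i\partial_k-x_k\partial_i$ and $v_{ik}=|x|^{-1}L_{ik}u$. By Hardy's inequality, $v_{ik}\in H^1(\R^d)$. It vanishes a.e. on $\{u=0\}$ and has zero mean on spheres, so \eqref{eq:FH} applies to it. Its transform of order one is $L_{ik}g$, where $g$ is the transform of order two of $u$. Moreover, $L_{ik}$ preserves the degree, and $\sum_{i<k}\|L_{ik}Y\|^2=\ell(\ell+d-2)\|Y\|^2$ for $Y$ of degree $\ell$. By \eqref{eq:D12}, $D_2\geq2(d-5)m_1+1$. Consequently,
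$$
Q_2(u)\geq\sum_{i<k}\int\left(2(d-5)|\nabla v_{ik}|^2+\frac{v_{ik}^2}{|x|^2}\right),\qquad Q_1(u)=(d-3)\sum_{i<k}\int v_{ik}^2.
$$
Combining this with \eqref{eq:FH}, \eqref{eq:stab} and $\kappa\leq\kappa_d$, we find that all the $v_{ik}$ vanish. So $u$ is radial.
\end{proof}

\subsection{Resolution of the radial problem}

\begin{proposition}\label{prop:ballB}
Let $d\geq6$ and $\kappa>0$. Assume that either $\mu(\kappa)\geq0$ or
\begin{equation}\label{eq:cond}
(\kappa-j^2)(\kappa/\pi^2)^{1/(d-1)}\leq\nu^2-\tfrac14.
\end{equation}
If $u$ is a radial minimiser, then $\mu=\Gamma(B_1,-\kappa)$ and $\{u\neq0\}=B_1$ up to a set of measure zero.
\end{proposition}

\begin{proof}
The profile $u(r)$ is $C^1$ on $(0,\infty)$. The open set $\{(u,u')\neq(0,0)\}$ differs from $\{u\neq0\}$ by a countable set. The restriction of $u$ to each component $(r_0,r_1)$ of this open set belongs to $H^2(\R^d)$. These restrictions are all minimisers, because $A$ is additive and non-negative on them.

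It suffices to exclude $r_0>0$. Indeed, there is then a single component and $u\in H_0^2(B_1)$. So $u$ is a first eigenfunction of $B_1$, and it is analytic there. We therefore assume that $u$ lives on $(r_0,r_1)$, with $r_0>0$ and $r_1^d-r_0^d\leq1$, and we construct an admissible $v$ with $A(v)<0$.

\emph{Step 1: factorisation.} If $\mu\geq0$, set $\alpha=0$, $\delta=\kappa$ and $\gamma=\mu$. If $\mu<0$, the symbol $|\xi|^4-\kappa|\xi|^2-\mu$ takes negative values, since $A(u)=0$. It thus equals $(|\xi|^2-\alpha^2)(|\xi|^2-\beta^2)$ with $0<\alpha<\beta$ and $\alpha^2+\beta^2=\kappa$. In this case set $\delta=\beta^2-\alpha^2$ and $\gamma=0$. In both cases $\delta>0$ and
\begin{equation}\label{eq:fact}
A(u)=\int(\Delta u+\alpha^2u)^2-\delta\int(|\nabla u|^2-\alpha^2u^2)-\gamma\int u^2.
\end{equation}

Let $\varphi(r)=r^{-\nu}J_\nu(\alpha r)$, or $\varphi=1$ if $\alpha=0$, and let $\varrho=r^{d-1}\varphi^2$. We claim that, on $(0,r_1]$, $\varphi$ is positive and non-increasing and $\varrho$ is strictly increasing. This is clear for $\alpha=0$.

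For $\alpha>0$, expand $u$ in Dirichlet eigenfunctions of the Laplacian on the annulus. Since $A(u)=0$, the first such eigenvalue is at most $\beta^2$. It is at least $j^2$ by the Faber--Krahn inequality. It is also at least $\pi^2/(r_1-r_0)^2$, as $d\geq3$, and $r_1-r_0\leq r_1^{1-d}$. Hence $\alpha^2\leq\kappa-j^2$ and $\pi^2r_1^{2d-2}\leq\kappa$. By \eqref{eq:cond}, $\alpha^2r_1^2\leq\nu^2-1/4$. For $0<x^2\leq\nu^2-1/4$, Bessel's equation shows that $\sqrt xJ_\nu(x)$ is positive, convex and increasing. Also $(x^{-\nu}J_\nu)'=-x^{-\nu}J_{\nu+1}<0$ there. The claim follows.

\emph{Step 2: the competitor.} Let $z=\varrho\,(u/\varphi)'$. It vanishes at $r_0$ and $r_1$, and $z'=r^{d-1}\varphi(\Delta u+\alpha^2u)$. In the variable $\zeta=\int_{r_0}^r\varrho$, formula \eqref{eq:fact} reads
\begin{equation}\label{eq:z}
\frac{A(u)}{|\Sp|}=\int\left(\frac{dz}{d\zeta}\right)^2d\zeta-\delta\int\frac{z^2}{\varrho(r)^2}\,d\zeta-\gamma\int u^2r^{d-1}dr.
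\end{equation}
Define $\hat r<r$ by $\int_0^{\hat r}\varrho=\int_{r_0}^r\varrho$. Since $\varphi^2$ is non-increasing, the image $\hat r_1$ of $r_1$ satisfies $\hat r_1^d\leq r_1^d-r_0^d\leq1$. Set $\hat z(\hat r)=|z(r)|$ and
$$
v(\hat r)=\varphi(\hat r)\int_{\hat r}^{\hat r_1}\frac{\hat z}{\varrho},
$$
extended by zero. We have $\hat z=O(\hat r^{d/2})$ at the origin and $\hat z(\hat r_1)=0$. Hence $v\in H_0^2(B_{\hat r_1})$, and \eqref{eq:z} holds for $v$, with $\hat z$ and $\hat r$ in place of $z$ and $r$.

The first integral in \eqref{eq:z} is unchanged. The second strictly increases, because $\varrho(\hat r)<\varrho(r)$. If $\gamma>0$ then $\varphi=1$, so $r\mapsto\hat r$ preserves volume and
$$
v(\hat r)\geq\int_r^{r_1}\frac{|z|}{\varrho}\geq|u(r)|.
$$
In that case the third integral does not decrease. Thus $A(v)<A(u)=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

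When Propositions~\ref{prop:radialB} and~\ref{prop:ballB} both apply, we have $\Gamma(\Omega,-\kappa)\geq\mu=\Gamma(B_1,-\kappa)$. In case of equality, a first eigenfunction of $\Omega$ is a minimiser, so $\Omega$ is a ball up to a null set. For (1) and (2) it remains to check their hypotheses.

(1) We first show that $\Lambda(B_1)=j_{\nu+1,1}^2<\kappa_d$ for $d\geq8$. For $d=8$, the values $j_{3,1}=6.3801\ldots$ and $j_{4,1}=7.5883\ldots$ give
$$
(j_{4,1}/j_{3,1})^2<1.415<1.427<\tfrac65\,2^{1/4}.
$$
The ratio $j_{\nu+1,1}/j_{\nu,1}$ decreases with $\nu$, since $j_{\nu,1}$ is positive and concave in $\nu\geq0$ \cite{Elb}. The ratio $\kappa_d/j^2$ increases with $d$. This proves the inequality for all $d\geq8$.

The function $\mu$ is concave and finite, hence continuous, and $\mu(0)>0$. Suppose that it vanishes at some $\kappa\in(0,\Lambda(B_1))$. Both propositions then apply and give $\Gamma(B_1,-\kappa)=0$, which is impossible below the buckling load. Hence $\mu\geq0$ on $[0,\Lambda(B_1)]$, and both propositions apply for $0<\kappa\leq\Lambda(B_1)$.

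(2) As $d\to\infty$, each of $j_{\nu,1}$, $j_{\nu+1,1}$ and $j_{\nu,2}$ is equivalent to $\nu$. Thus $\kappa_d\sim2\nu^2$. We may assume $\delta<1$. For $\kappa\leq(2-\delta)\Lambda(B_1)$, the left-hand side of \eqref{eq:cond} is at most $(1-\delta+o(1))\nu^2$. Both propositions therefore apply for large $d$.

(3) Let $\alpha=j_{\nu,1}$, $\beta=j_{\nu,2}$ and $\kappa=\alpha^2+\beta^2$. De Coster, Nicaise and Troestler \cite{DNT} determined the first eigenvalue of the ball in every dimension. For this value of $\kappa$, it is $\Gamma(B_1,-\kappa)=-\alpha^2\beta^2$. Consider
$$
u=r^{-\nu}\left(\frac{J_{\nu+1}(\alpha r)}{J_{\nu+1}(\alpha)}-\frac{J_{\nu+1}(\beta r)}{J_{\nu+1}(\beta)}\right)\omega_1.
$$
It solves $(\Delta+\alpha^2)(\Delta+\beta^2)u=0$. It satisfies the clamped conditions, since $xJ_{\nu+1}'=xJ_\nu-(\nu+1)J_{\nu+1}$. So $u$ is a first eigenfunction, and $\Delta u=(\beta^2-\alpha^2)\omega_1$ on $\partial B_1$.

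The function $u_\eps(x)=u(e^{-\eps}x_1,e^\eps x_2,x_3,\dots,x_d)$ lives on an ellipsoid of volume $|B_1|$. The integration by parts behind Hadamard's formula (see \cite[Section~4]{FL}) shows that the derivative of its Rayleigh quotient at $\eps=0$ is
$$
-\|u\|_2^{-2}\int_{\partial B_1}(\Delta u)^2(\omega_1^2-\omega_2^2)<0.
$$
For small $\eps>0$, the ellipsoid therefore has a smaller first eigenvalue than the ball.\qed

\appendix

\section{Differentiability of the energy along the flows}

We fix $i$ and write $X=X_i$, $\omega=\omega_i$ and $m_\ell=m_s(\ell+\nu,t)$. As before, $M=\sum_\ell m_\ell\Pi_\ell$. For an operator $K$ on the sphere, set
$$
\mathcal DK=KX+X^*K=[K,X]+(d-1)\omega K.
$$

\begin{lemma}\label{lem:C2}
Let $0<s<d/2$. The quadratic forms of $\mathcal DM$ and $\mathcal D^2M$ are bounded in absolute value by a constant times that of $M$, uniformly in $t$. For $u\in\dot H^s$, the function $\eps\mapsto E_s(T^i_\eps u)$ is $C^2$. Its derivative of order $k\leq2$ is $\int_\R(\mathcal D^kM\,g_\eps,g_\eps)\,dt$, where $g_\eps$ is the transform of $T^i_\eps u$.
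\end{lemma}

\begin{proof}
All constants below are independent of $t$ and $\ell$. The digamma function satisfies $|\psi^{(k)}(z)|\leq|\psi^{(k)}(\operatorname{Re}z)|$ for $k\geq1$ and $\operatorname{Re}z>0$. Hence the first two derivatives of $\log m_\ell$ in $\ell$ are $O((1+\ell)^{-1})$ and $O((1+\ell)^{-2})$. It follows that $m_{\ell+1}$ is comparable to $m_\ell$, and that
\begin{equation}\label{eq:diff}
|m_{\ell+1}-m_\ell|\leq\frac{Cm_\ell}{1+\ell},\qquad|m_{\ell+2}-2m_{\ell+1}+m_\ell|\leq\frac{Cm_\ell}{(1+\ell)^2}.
\end{equation}
Call an operator $K$ \emph{controlled} if it changes the degree by at most two and $\|K\Pi_\ell\|\leq Cm_\ell$. The form of a controlled operator is bounded by a constant times that of $M$.

By \eqref{eq:X}, $X=X^-+X^+$, where $X^\pm$ changes the degree by $\pm1$ and has norm $O(1+\ell)$ on degree $\ell$. By \eqref{eq:diff}, $[M,X]$ and $\mathcal DM$ are controlled. Next,
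$$
\mathcal D^2M=[[M,X],X]+(d-1)\big(\omega[M,X]+[\omega,X]M+\omega\mathcal DM\big),
$$
and $[X,\omega]=1-\omega^2$. So only the double commutator needs attention.

Its parts from degree $\ell$ to degree $\ell\pm2$ are $(m_{\ell\pm2}-2m_{\ell\pm1}+m_\ell)X^\pm X^\pm$, which are controlled. Its part preserving the degree $\ell\geq1$ is
$$
2(2m_\ell-m_{\ell+1}-m_{\ell-1})X^-X^++2(m_\ell-m_{\ell-1})(X^+X^--X^-X^+),
$$
and it vanishes for $\ell=0$. We must show that $X^+X^--X^-X^+=O(1+\ell)$. On degree $\ell$, formula \eqref{eq:X} gives
$$
X^-X^+=-\ell(\ell+d-1)\,\omega^-\omega^+,\qquad X^+X^-=-(\ell-1)(\ell+d-2)\,\omega^+\omega^-.
$$
The degree-preserving part of the bounded operator $[X,\omega]$ is
$$
(2\ell+d-1)\,\omega^-\omega^+-(2\ell+d-3)\,\omega^+\omega^-.
$$
Hence $\omega^-\omega^+-\omega^+\omega^-=O((1+\ell)^{-1})$, and the required bound follows.

For $u\in C_c^\infty(\R^d\setminus\{0\})$, the formulas for the derivatives follow from \eqref{eq:mellin} and $\partial_\eps g_\eps=Xg_\eps$. Gr\"onwall's lemma then gives $E_s(T^i_\eps u)\leq e^{C|\eps|}E_s(u)$. So $T^i_\eps$ extends to a strongly continuous group on $\dot H^s$. The extension is still given by composition, by Sobolev's inequality. The bounds on the forms allow us to pass to the limit in the derivatives, locally uniformly in $\eps$.
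\end{proof}

\begin{thebibliography}{DSZ2}

\bibitem[AJ]{AJ} N. Abatangelo and S. Jarohs, \emph{Oscillatory phenomena for higher-order fractional Laplacians}, arXiv:2205.12610.

\bibitem[AL]{AL} F. J. Almgren and E. H. Lieb, \emph{Symmetric decreasing rearrangement is sometimes continuous}, J. Amer. Math. Soc. 2 (1989).

\bibitem[AB]{AB} M. S. Ashbaugh and R. D. Benguria, \emph{On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions}, Duke Math. J. 78 (1995).

\bibitem[CD]{CD} M. J. Colbrook and C. Drysdale, \emph{Shape optimisation of the least-modulus transmission eigenvalue}, arXiv:2612.11120.

\bibitem[DSZ1]{DSZ1} G. Dai, Y. Sun and Y. Zhang, \emph{Rayleigh's conjecture for clamped plates in dimensions four and five}, arXiv:2611.29957.

\bibitem[DSZ2]{DSZ2} G. Dai, Y. Sun and Y. Zhang, \emph{Proof of the P\'olya--Szeg\H{o} conjecture up to dimension $47$}, arXiv:2611.15243.

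\bibitem[DNT]{DNT} C. De Coster, S. Nicaise and C. Troestler, \emph{Nodal properties of eigenfunctions of a generalized buckling problem on balls}, Positivity 19 (2015); arXiv:1408.6180.

\bibitem[Elb]{Elb} \'A. Elbert, \emph{Concavity of the zeros of Bessel functions}, Studia Sci. Math. Hungar. 12 (1977).

\bibitem[FH]{FH} P. Freitas and A. Henrot, \emph{On the first twisted Dirichlet eigenvalue}, Comm. Anal. Geom. 12 (2004).

\bibitem[FL]{FL} P. Freitas and R. Leylekian, \emph{Extremal problems for clamped plates under tension}, arXiv:2507.07040.

\bibitem[Her]{Her} I. W. Herbst, \emph{Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$}, Comm. Math. Phys. 53 (1977).

\bibitem[LS]{LS} H. B. Lawson and J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973).

\bibitem[Lio]{Lio} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

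\bibitem[Nad]{Nad} N. S. Nadirashvili, \emph{Rayleigh's conjecture on the principal frequency of the clamped plate}, Arch. Rational Mech. Anal. 129 (1995).

\bibitem[SKM]{SKM} S. G. Samko, A. A. Kilbas and O. I. Marichev, \emph{Fractional integrals and derivatives}, Gordon and Breach, 1993.

\bibitem[Sur]{Sur} D. Suragan, \emph{Rayleigh's conjecture in dimensions four and five}, arXiv:2611.11250.

\bibitem[Tal]{Tal} G. Talenti, \emph{On the first eigenvalue of the clamped plate}, Ann. Mat. Pura Appl. 129 (1981).

\bibitem[TZ]{TZ} Tang and Zhang, \emph{Proof of the planar P\'olya--Szeg\H{o} buckling conjecture}, preprint (2026), as cited in \cite{Sur,DSZ2}.

\bibitem[WYY]{WYY} J. Wei, Z. Yan and Z. Ye, \emph{On Dolbeault's conjecture}, arXiv:2610.14359.

\bibitem[Wei]{Wei} H. F. Weinberger, \emph{An isoperimetric inequality for the $N$-dimensional free membrane problem}, J. Rational Mech. Anal. 5 (1956).

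\bibitem[Xin]{Xin} Y. L. Xin, \emph{Some results on stable harmonic maps}, Duke Math. J. 47 (1980).

\bibitem[Yaf]{Yaf} D. Yafaev, \emph{Sharp constants in the Hardy--Rellich inequalities}, J. Funct. Anal. 168 (1999).

\end{thebibliography}

\end{document}
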